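# Near-Optimal Lattice Hardness for Learning Intersections of Halfspaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weakly learning an intersection of $k$ halfspaces in dimension $N$ takes time $N^{\Omega(k/\log\log k)}$, for improper learners and all $k\le N^{1/2-\varepsilon}$. The assumption is that approximating GapSVP or SIVP within polynomial factors takes exponential quantum time. The best earlier bound under this assumption, due to Tiegel, is $N^{\Omega(k/(\log k+\log\log N))}$, which is trivial for $k=O(\log\log N)$. Our bound excludes polynomial time for every $k=\omega(1)$, and its exponent is within a factor $\log\log k$ of the one known for statistical query algorithms. It holds on the Boolean cube with polynomially bounded weights.

We also show that learners using polynomially many samples need time $N^{\Omega(k^2/\log^2k)}$ for $k\le N^{1/6}$. For $\sqrt N\le k\le 2^N$, we show that time $2^{\Omega(\sqrt{N\log k/\log N})}$ is necessary. This matches the margin-based algorithm of Patel and Vempala up to a factor $\log N$ in the exponent.

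The main idea is to put only the leading bits of the lattice secret into lookup tables, and to handle the remaining bits with polynomials.

## 1 Introduction

A single halfspace can be PAC learned in polynomial time under any distribution. We ask how the running time must grow when the target is an intersection of $k$ halfspaces. The learner may be *improper*, meaning that it can return any hypothesis it is able to evaluate. It may also be *weak*, meaning that it only has to beat a coin toss by a small amount.

**Definition 1.1.** A function $f:\mathbb R^N\to\{\pm1\}$ is an *intersection of $k$ halfspaces* if there are $w_1,\dots,w_k\in\mathbb R^N$ such that $f(x)=+1$ exactly when $\langle w_j,x\rangle>0$ for all $j$.

A *$(T,m,\theta)$-learner* receives $m\le T$ independent examples $(x,f(x))$, for any such $f$ and any distribution of $x$. It runs in time $T$ and outputs a hypothesis that can be evaluated in time $T$. With probability at least $2/3$, the hypothesis has error at most $\frac12-\theta$. *Learning in time $T$* means having a $(T,T,1/T)$-learner.

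**Previous hardness results.** Klivans and Sherstov [KS09] derived hardness for $k=N^{\varepsilon}$ from worst-case lattice problems. Daniely and Shalev-Shwartz [DS16] reached $k=\omega(\log N)$, assuming that random $K$-SAT formulas are hard to refute.

The strongest result from lattices is that of Tiegel [Tie24]. For $k=O(\sqrt N)$, he excludes time
$$N^{o\left(k/(\log k+\log\log N)\right)},\tag{1}$$
and hence polynomial time for $k=\omega(\log\log N)$.

Two results suggest that the exponent should be at least linear in $k$. Tiegel proves a bound of $N^{\Omega(k)}$ in the statistical query (SQ) model. Daniely and Vardi [DV21] prove hardness for $k=\omega(1)$, and $N^{\Omega(k)}$ for constant $k$, from average-case assumptions about local pseudorandom generators. To our knowledge, no lattice assumption was known to give a nontrivial bound for $k=O(\log\log N)$.

**Hardness assumption and main results.** For a full-rank lattice $L\subset\mathbb R^n$, let $\lambda_i(L)$ be the least radius of a centered ball that contains $i$ linearly independent vectors of $L$. In $\mathrm{GapSVP}_\alpha$ one is given $L$ and $d$, and must distinguish $\lambda_1(L)\le d$ from $\lambda_1(L)>\alpha d$. In $\mathrm{SIVP}_\alpha$ one must find $n$ linearly independent lattice vectors of length at most $\alpha\lambda_n(L)$.

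By *solving the lattice problems* we mean solving both of these with $\alpha=n^5$. The following assumption is implied by the one in [Tie24].

**Assumption 1.2.** No quantum algorithm solves the lattice problems in time $2^{o(n)}$.

Parameters that depend on $N$ are subject to a mild regularity convention, given in Section 3. Our main result replaces the denominator in (1) by $\log\log k$.

**Theorem 1.3** (see Theorem 4.1 for the full version). *Fix $0<\varepsilon<\frac12$, and let $k=k(N)\to\infty$ with $k\le N^{1/2-\varepsilon}$. Under Assumption 1.2, intersections of $k$ halfspaces in dimension $N$ cannot be learned in time*
$$N^{o(k/\log\log k)}.$$
*This holds even if the examples lie in $\{0,1\}^N$ and the weights are integers of size $N^{O(1)}$.*

The table compares the two time lower bounds for several values of $k$.

| $k$ | [Tie24] | Theorem 1.3 |
|---|---|---|
| $\omega(1)$ and $O(\log\log N)$ | none | $N^{\omega(1)}$ |
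| $\log N$ | $N^{\Omega(\log N/\log\log N)}$ | $N^{\Omega(\log N/\log\log\log N)}$ |
| $N^\gamma$, $0<\gamma<\frac12$ | $2^{\Omega(N^\gamma)}$ | $2^{\Omega(N^\gamma\log N/\log\log N)}$ |

Suppose the assumption holds with a fixed rate, so that time $2^{c_0n}$ is impossible for some $c_0>0$. Then the same reduction gives the bound $N^{\Omega(k/\log\log k)}$ for every large *constant* $k$.

The bound improves further when the learner uses fewer samples than time steps.

**Theorem 1.4.** *Let $9\le k\le N^{1/6}$. Under Assumption 1.2, intersections of $k$ halfspaces in dimension $N$ have no $(T,m,\theta)$-learner with*
$$\log(TN/\theta)\cdot\log(mN/\theta)=o\!\left(\Big(\frac{k\log N}{\log k}\Big)^{2}\right).$$

For $k\to\infty$, this gives the full bound $T=N^{\Omega(k)}$ whenever $m/\theta\le N^{k/\log^2k}$. If $m/\theta$ is polynomial in $N$, it gives $T=N^{\Omega(k^2/\log^2k)}$. The same argument reduces the number of halfspaces needed for hardness under subexponential assumptions (Corollary 5.2).

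Our last result covers large $k$.

**Theorem 1.5.** *Let $\sqrt N\le k\le 2^N$. Under Assumption 1.2, intersections of $k$ halfspaces in dimension $N$ cannot be learned in time $2^{o(\sqrt{N\log k/\log N})}$, even when the margin is $N^{-O(1)}$.*

For such margins, Patel and Vempala [PV26] give a learner running in time $2^{O(\sqrt{N\log k\log N})}$. The dependence on $\sqrt{\log k}$ in their exponent is therefore necessary, up to a factor $\log N$.

**Future work.** We do not obtain $N^{\Omega(k)}$ from Assumption 1.2 for learners with unrestricted sample size. That bound would be the best possible for the instances behind Theorem 1.3. Each of their examples violates at most one halfspace, so its label is the sign of a polynomial of degree $k$, and linear programming learns this in time $N^{O(k)}$.

Our results also say nothing about two halfspaces. Subexponential algorithms for that case were found only recently [APS26, Lu26].

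### 1.1 More on Previous Results

Our proofs use three ideas from earlier work.

The first is to mark the intervals on which a periodic function is negative by polynomials, and then to linearize these polynomials. Klivans and Sherstov [KS09] use quadratics. Tiegel [Tie24] trades higher degree for fewer halfspaces. Lemma 4.4 is his construction, with a sharper analysis of its dimension and margin.

The second is to tabulate the inner products of an example with all candidates for a block of the secret. Vardi [Var26] does this to prove hardness for juntas from Learning with Errors (LWE). Related conversions to sparse problems appear in [GVV22, BBTV25]. These reductions encode whole coordinates modulo $q=\mathrm{poly}(n)$, which costs $\Theta(\log n)$ bits per coordinate. In our setting that cost would give (1) again. The new step here is Lemma 4.3, which tabulates only $O(\log\log k)$ bits per coordinate.

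The third is Regev's quantum reduction [Reg09], in the continuous form due to Bruna, Regev, Song and Tang [BRST21]. Song, Zadik and Bruna [SZB21] used it to show that periodic functions of a hidden direction are hard to learn. Proposition 4.2 is a variant of these results. We include its proof because we need it for learners that use exponentially many samples.

## 2 Technical Overview

**The hard function.** Let $\sigma(t)=-1$ if $t$ is at distance less than $\frac14$ from an integer, and $\sigma(t)=+1$ otherwise. Consider
$$f_a(x,z)=\sigma(z-\langle a,x\rangle),$$
where $x\in\mathbb R^n$ is Gaussian, $z\in[0,1)$, and the secret $a$ has norm $O(\sqrt n)$. Learning $f_a$ in time $2^{o(n)}$ would contradict Assumption 1.2.

We therefore want a feature map, independent of $a$, under which $f_a$ becomes an intersection of $k$ halfspaces. Its dimension $N$ should be as small as possible.

**Polynomials alone.** The phase $z-\langle a,x\rangle$ ranges over $O(n)$ periods of $\sigma$. Divide these into $k$ windows of $r=O(n/k)$ periods each. For each window, a polynomial of degree $2r$ in the phase is negative exactly on that window's negative intervals.

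In [Tie24] the number of monomials is bounded by $n^{O(r)}$, which leads to (1). The exact count is $\binom{n+1+2r}{2r}=k^{O(r)}$. This observation already gives a lower bound of $N^{\Omega(k/\log k)}$. The loss that remains comes from paying $\log k$ in the exponent for every period in a window.

**Using tables to remove periods.** Only the phase modulo $1$ matters, so we may replace it by a congruent quantity with a smaller range.

Split the coordinates into blocks of size $b$, and round $a$ to multiples of $1/b$. For each block and each of $b^{O(b)}$ rounded candidates $u$, add the fractional part of $\langle u,x\rangle$ as a feature. The rounded secret then contributes $O(n/b)$ terms to the phase, each in $[0,1)$.

The rounding error is far too large to be treated as noise. We keep it as an exact linear term, whose size is at most $n/b$. The new phase has only $O(n/b)$ periods, and the window construction gives
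$$\log N=O\!\left(\frac{n}{bk}\,(\log k+b\log b)\right).$$
Taking $b\approx\log k/\log\log k$ yields $\log N=O\big(\frac nk\log\log k\big)$, as Theorem 1.3 requires.

**The other two bounds.** Among $m$ Gaussian examples, the phase visits only $O(\sqrt{n\log m})$ periods. Covering just these gives Theorem 1.4. For Theorem 1.5 there are enough halfspaces to guess the contribution of each of several large blocks. We then need quadratic features only within blocks.

## 3 Preliminaries

**Notation.** Logarithms are to base $2$, and $\log\log t$ stands for $\max\{1,\log\log t\}$. Norms are Euclidean. We write $\{t\}\in[0,1)$ for the fractional part of $t$. Lattice inputs have $\mathrm{poly}(n)$ bits, and $n$ is sufficiently large. As in [Reg09], we suppress the rounding of real numbers to $\mathrm{poly}(n)$ bits.

In asymptotic statements, the functions $k$, $\log T$, $\log m$ and $\log(1/\theta)$ of $N$ are *regular*. This means that they are nondecreasing, are computable in time $\mathrm{poly}(N)$, and grow by at most a constant factor from $N$ to $N+1$.

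**Margin.** An intersection of halfspaces has *margin $\rho$* on a set $X$ if $X$ and $w_1,\dots,w_k$ lie in the unit ball, and $|\min_j\langle w_j,x\rangle|\ge\rho$ for all $x\in X$.

**Gaussians and lattices.** Let $\nu_s$ be the distribution on $\mathbb R^n$ with density $s^{-n}e^{-\pi\|x\|^2/s^2}$. A sample from $\nu_s$ has norm at most $s\sqrt n$, except with probability $2^{-\Omega(n)}$. For $x\sim\nu_1$,
$$\Pr[|\langle a,x\rangle|>R]\le 2e^{-\pi R^2/\|a\|^2}.$$

Let $D_{L,s}$ be the distribution on $L$ with mass proportional to $e^{-\pi\|x\|^2/s^2}$. The dual lattice $L^*$ satisfies $1\le\lambda_1(L^*)\lambda_n(L)\le n$ [Ban93]. Distances between distributions are in total variation.

**Fact 3.1** ([Reg09]).

(a) (Lemma 2.11 and Claim 3.9.) Let $s_1=\sqrt{s^2+s_0^2}$, and suppose $ss_0/s_1\ge\sqrt n/\lambda_1(L^*)$. Then the sum of independent samples from $D_{L,s}$ and $\nu_{s_0}$ is within $4\cdot2^{-n}$ of $\nu_{s_1}$.

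(b) (Lemma 3.2.) For $s>2^{2n}\lambda_n(L)$, one can sample within $2^{-\Omega(n)}$ of $D_{L,s}$ in polynomial time.

(c) (Lemma 3.14.) Let $d<\lambda_1(L^*)/2$. Suppose an oracle returns the closest vector of $L^*$ to any point within distance $d$ of $L^*$. Then a polynomial-time quantum algorithm with this oracle samples within $2^{-\Omega(n)}$ of $D_{L,\sqrt n/(\sqrt2d)}$.

(d) (Lemmas 3.17 and 3.20.) Both $\mathrm{SIVP}_{2n^{4.5}}$ and $\mathrm{GapSVP}_{100n^4}$ reduce in polynomial time to sampling from $D_{L,s}$, given $L$ and $s>n^4/\lambda_1(L^*)$.

**Boosting.** We use boosting in a form whose sample bound does not depend on $T$.

**Fact 3.2** ([Sch90, Fre95]). For any $\zeta>0$, a $(T,m,\theta)$-learner yields a learner that has error at most $\zeta$ with probability at least $0.99$. The new learner uses $(m/(\theta\zeta))^{O(1)}$ examples. Its running time and evaluation time are $(TN/(\theta\zeta))^{O(1)}$. It calls the original learner only on reweightings of the input distribution.

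**Square waves and embeddings.** Let $\sigma$ and $f_a$ be as in Section 2. The jumps of $\sigma$ form the set $J=\frac14+\frac12\mathbb Z$. Put $\kappa=n^{-2}$, and define
$$\Omega_a(R)=\big\{(x,z)\in\mathbb R^n\times[0,1):\ \|x\|\le\sqrt n,\ \ |\langle a,x\rangle|\le R,\ \ \mathrm{dist}(z-\langle a,x\rangle,J)\ge\kappa\big\}.$$
If $\|a\|\le2\sqrt n$ and $R=2n$, the second condition follows from the first.

**Definition 3.3.** For $n\le N$, an *$(n,N,k,R)$-embedding* is a map $\Phi:\mathbb R^n\times[0,1)\to\mathbb R^N$, computable in time $N^{O(1)}$, with the following property. For every $a$ with $\|a\|\le2\sqrt n$, there is an intersection $F_a$ of at most $k$ halfspaces such that $F_a\circ\Phi=f_a$ on $\Omega_a(R)$.

The embedding has margin $\rho$ if every $F_a$ has margin $\rho$ on $\Phi(\Omega_a(R))$.

The values of $\Phi$ for $\|x\|>\sqrt n$ are irrelevant, and we set them to zero. We may also pad $\Phi$ with zero coordinates.

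## 4 Hardness Under Lattice Assumptions

The full version of Theorem 1.3 covers all $k$ up to order $\sqrt N$.

**Theorem 4.1.** *There is an absolute constant $c>0$ such that the following holds. Let $9\le k\le\sqrt N/3$ and $Q=\min\{k,\sqrt N/k\}$, and suppose*
$$n\le c\,k\cdot\frac{\log N}{\log k}\cdot\frac{\log Q}{\log\log Q}.\tag{2}$$
*Suppose also that intersections of $k$ halfspaces in dimension $N$ with margin $N^{-4}$ can be learned in time $T$, where $TN\le2^{cn}$. Then the lattice problems in dimension $n$ can be solved in quantum time $(TN)^{O(1)}$.*

The proof uses three statements. The first reduces our task to constructing an embedding, and is proved in Appendix A.

**Proposition 4.2.** *There are absolute constants $c_1>0$ and $C_1\ge1$ such that the following holds. Suppose we have an $(n,N,k,R)$-embedding $\Phi$ and a $(T,m,\theta)$-learner for intersections of $k$ halfspaces in dimension $N$, with*
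$$TN/\theta\le2^{c_1n}\qquad\text{and}\qquad R\ge\min\Big\{2n,\ C_1\sqrt{n\log(nm/\theta)}\Big\}.$$
*Then the lattice problems in dimension $n$ can be solved in quantum time $(TN/\theta)^{O(1)}$. The learner need only succeed on the targets $F_a$, under distributions supported on $\Phi(\Omega_a(R))$.*

The second statement reduces the number of periods from $O(n)$ to $O(n/b)$.

**Lemma 4.3** (Partial tables). *Let $b,G$ be positive integers with $n\le Gb$, and put $S=(2b^2+1)^b$. There is an explicit map $\psi:\mathbb R^n\times[0,1)\to\mathbb R^M$, with $M\le2GS$, that has the following property.*

*For every $a$ with $\|a\|\le2\sqrt n$, there is $v\in\mathbb R^M$ with $\|v\|^2\le12G$ such that, whenever $\|x\|\le\sqrt n$,*
$$\langle v,\psi(x,z)\rangle\equiv z-\langle a,x\rangle\pmod 1,\qquad|\langle v,\psi(x,z)\rangle|\le4G,\qquad\|\psi(x,z)\|^2\le2GS.$$

*Proof.* Partition the coordinates into $G$ blocks of size at most $b$, allowing empty blocks. Let $U_g$ be the set of vectors supported on block $g$ with all entries in $\frac1b\mathbb Z\cap[-b,b]$. Then $|U_g|\le S$. Define
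$$\psi(x,z)=\Big(z,\ x,\ \big(\{\langle u,x\rangle\}\big)_{g\le G,\ u\in U_g}\Big).$$
Both the dimension of $\psi$ and, for $\|x\|\le\sqrt n$, its squared norm are at most $1+Gb+GS\le2GS$.

Round each entry of $a$ toward zero to a multiple of $1/b$. Call the result $\hat a$, and put $\alpha=a-\hat a$. Then $\|\alpha\|\le\sqrt n/b$, so
$$\|\alpha\|^2\le G\qquad\text{and}\qquad|\langle\alpha,x\rangle|\le n/b\le G.$$

Let $a_g$ and $\hat a_g$ be the restrictions of $a$ and $\hat a$ to block $g$, and put $c_g=\lceil\|a_g\|/b\rceil$. Each entry of $\hat a_g$ lies in $\frac1b\mathbb Z$ and has absolute value at most $c_gb$. Hence $\hat a_g$ is a sum of $c_g$ elements of $U_g$. Let $c_{g,u}$ be the number of times $u$ occurs in this sum.

Using $c_g\le1+\|a_g\|/b$ and $\|a\|^2\le4Gb$, we get
$$\sum_gc_g\le G+\frac{\sqrt G\,\|a\|}{b}\le3G,\qquad\sum_{g,u}c_{g,u}^2\le\sum_gc_g^2\le2G+\frac{2\|a\|^2}{b^2}\le10G.$$

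Take $v=\big(1,-\alpha,(-c_{g,u})_{g,u}\big)$. Then $\|v\|^2\le1+G+10G\le12G$, and
$$\langle v,\psi(x,z)\rangle=z-\langle\alpha,x\rangle-\sum_{g,u}c_{g,u}\{\langle u,x\rangle\}.$$
The $c_{g,u}$ are integers, so the last sum is congruent to $\langle\hat a,x\rangle$ modulo $1$. This proves the congruence. That sum also lies in $[0,3G]$, so the whole expression lies in $[-4G,G+1]$. ∎

The third statement turns a square wave with few periods into an intersection of halfspaces.

**Lemma 4.4** (Windows). *Let $k,r,D,M$ be positive integers and $A>0$, with $2D+1\le kr\le A^2$. There is an explicit map $V$ from the ball of radius $A$ in $\mathbb R^M$ to the unit ball in dimension $\binom{M+2r}{2r}$ that has the following property.*

*For every $v$ with $\|v\|\le A$, there are $w_1,\dots,w_k$ in the unit ball such that, whenever $\|u\|\le A$, $|\langle v,u\rangle|\le D$ and $\mathrm{dist}(\langle v,u\rangle,J)\ge\kappa$:*

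1. *$\sigma(\langle v,u\rangle)=+1$ if and only if $\langle w_j,V(u)\rangle>0$ for all $j$;*
2. *$|\langle w_j,V(u)\rangle|\ge\kappa\,\big(r/(22A^2)\big)^{2r}$ for all $j$.*

*Proof.* Split the integers $-D,\dots,-D+kr-1$ into windows $W_1,\dots,W_k$ of $r$ consecutive integers each. Define
$$p_j(t)=\prod_{i\in W_j}\big((t-i)^2-\tfrac1{16}\big).$$

Let $|t|\le D$ and $\mathrm{dist}(t,J)\ge\kappa$. If $\sigma(t)=+1$, every factor of every $p_j$ is positive. If $\sigma(t)=-1$, exactly one integer $i$ satisfies $|t-i|<\frac14$. This integer lies in $[-D,D]$, hence in some window $W_j$, and then $p_j(t)<0$.

The $2r$ roots of $p_j$ lie in $J$ and are spaced $\frac12$ apart. The root nearest to $t$ is at distance at least $\kappa$. For $\ell\ge2$, the $\ell$-th nearest is at distance at least $(\ell-1)/4$. Since $(2r-1)!=(2r)!/(2r)\ge(r/e)^{2r}$, we obtain
$$|p_j(t)|\ge\kappa\,\frac{(2r-1)!}{4^{2r-1}}\ge\kappa\Big(\frac r{11}\Big)^{2r}.\tag{3}$$

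The symmetric tensors of order $2r$ over $\mathbb R^{M+1}$ form a Euclidean space of dimension $\binom{M+2r}{2r}$. In the usual orthonormal basis of this space, set
$$V(u)=\frac{(A,u)^{\otimes2r}}{(\sqrt2A)^{2r}}.$$
Each coordinate is an explicit multiple of a monomial in $u$, and $\|V(u)\|\le1$.

Let $w_j$ be the orthogonal projection onto the symmetric tensors of
$$\frac1{(\sqrt2A)^{2r}}\bigotimes_{\beta:\ p_j(\beta)=0}(-\beta/A,\ v).$$
Every root satisfies $|\beta|\le kr\le A^2$. Each tensor factor therefore has norm at most $\sqrt2A$, and $\|w_j\|\le1$. Finally,
$$\langle w_j,V(u)\rangle=\frac{p_j(\langle v,u\rangle)}{(2A^2)^{2r}}.$$
Both claims now follow from the sign analysis and (3). ∎

*Proof of Theorem 4.1.* By Proposition 4.2 with $m=T$ and $\theta=1/T$, it suffices to take $c\le c_1/2$ and construct an $(n,N,k,2n)$-embedding with margin $N^{-4}$.

**Parameters.** Let $b$ be the largest integer with $S=(2b^2+1)^b\le Q$. Since $Q\ge3$, we have $b\ge1$. Maximality gives $b=\Omega(\log Q/\log\log Q)$. Set
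$$r=\Big\lfloor\frac{\log N}{2\log(kS)}\Big\rfloor,\qquad G=\Big\lfloor\frac{kr}9\Big\rfloor.$$

Because $kS\le\sqrt N$, we have $r\ge1$, and hence $G\ge1$. Because $S\le k$, we have $r\ge\log N/(8\log k)$. Therefore
$$Gb\ge\frac{krb}{18}\ge\frac{kb\log N}{144\log k}.$$
For small enough $c$, condition (2) implies $n\le Gb$. In particular, $n\le kSr\le(kS)^{2r}\le N$.

**The target is an intersection of $k$ halfspaces.** Take $\psi$ and $v$ from Lemma 4.3. Apply Lemma 4.4 with $D=4G$ and $A^2=krS$. Its hypotheses hold: since $S\ge3$,
$$2D+1\le9G\le kr\le A^2,\qquad\|\psi\|^2\le2GS\le A^2,\qquad\|v\|^2\le12G\le A^2.$$

Put $\Phi=V\circ\psi$. Both $\sigma$ and $J$ are invariant under integer shifts. So on $\Omega_a(2n)$, the number $t=\langle v,\psi(x,z)\rangle$ satisfies
$$|t|\le D,\qquad\mathrm{dist}(t,J)\ge\kappa,\qquad\sigma(t)=f_a(x,z).$$
Lemma 4.4 now supplies the $k$ halfspaces.

**Dimension and margin.** We have $M/(2r)\le kS/9$ and $kS\ge27$. The dimension is thus
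$$\binom{M+2r}{2r}\le\Big(e\Big(1+\frac{kS}9\Big)\Big)^{2r}\le(kS)^{2r}\le N.$$
The margin is at least
$$\kappa\,(22kS)^{-2r}\ge n^{-2}(kS)^{-4r}\ge N^{-4}.\qquad∎$$

*Proof of Theorem 1.3.* If $k\le N^{1/2-\varepsilon}$, then $k^{2\varepsilon}\le Q\le k$. So (2) holds for every
$$n\le n_0(N):=\frac{2\varepsilon c\,k\log N}{\log\log k}.$$

Given $n$, choose the least $N$ with $n_0(N)\ge n$. By regularity, $n_0(N)=O(n)$. Suppose $T=N^{o(k/\log\log k)}$. Since $k\to\infty$, we get $\log(TN)=o(n_0(N))=o(n)$. Theorem 4.1 then solves the lattice problems in time $2^{o(n)}$, a contradiction.

**The Boolean cube.** Construct the embedding in dimension $N'=\lfloor N/(C\log N)\rfloor$, for a large constant $C$. For large $N$ we have $k\le(N')^{1/2-\varepsilon/2}$, so $n_0$ changes only by a constant factor.

Let $\rho=(N')^{-4}$, and choose an integer $p=O(\log N)$ with $2^{-p}\le\rho/(4N')$. Round all coordinates of $\Phi$ and of the $w_j$ toward zero to multiples of $2^{-p}$. Each inner product changes by at most $2N'2^{-p}\le\rho/2$, so all labels are preserved.

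Encode each rounded feature $\phi$ by the $p+2$ bits of the integer $2^p(\phi+1)$, and add one coordinate equal to $1$. This uses at most $N$ bits. After multiplication by $2^{2p}$, each inner product is a linear form in these bits with integer weights of size $N^{O(1)}$. Proposition 4.2 applies to the resulting embedding. ∎

For constant $k$, choose $N$ in the same way, and suppose $T=N^{c'k/\log\log k}$. If $k/\log\log k\ge1/c'$, the lattice algorithm runs in time $2^{O(c'n)}$, with an implied constant independent of $k$. This proves the fixed-rate statement after Theorem 1.3.

## 5 Few Samples and Many Halfspaces

We first prove the full version of Theorem 1.4.

**Theorem 5.1.** *There is an absolute constant $c>0$ such that the following holds. Let $9\le k\le N^{1/6}$. Suppose intersections of $k$ halfspaces in dimension $N$ have a $(T,m,\theta)$-learner, and*
$$n\le\frac{c\,(k\log N/\log k)^2}{\log(mN/\theta)},\qquad TN/\theta\le2^{cn}.\tag{4}$$
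*Then the lattice problems in dimension $n$ can be solved in quantum time $(TN/\theta)^{O(1)}$.*

*Proof.* Let $r=\lfloor\log N/(6\log k)\rfloor$, so that $r\ge\log N/(12\log k)$. For small enough $c$, condition (4) gives
$$n\le\frac{(kr)^2}{16C_1^2\log(mN/\theta)}\le k^2r\le N.\tag{5}$$

Put $D=\lfloor(kr-1)/2\rfloor$ and $R=D-1$. Then $R\ge kr/4$, so (5) implies $R\ge C_1\sqrt{n\log(nm/\theta)}$.

Apply Lemma 4.4 with $u=(z,x)$, $v=(1,-a)$, $M=n+1$ and $A^2=5k^2r$. On $\Omega_a(R)$ we have $\|u\|^2,\|v\|^2\le5n\le A^2$ and $|\langle v,u\rangle|\le D$. The resulting dimension is
$$\binom{n+1+2r}{2r}\le\Big(\frac{e(k^2+3)}2\Big)^{2r}\le k^{6r}\le N.$$
This gives an $(n,N,k,R)$-embedding, and Proposition 4.2 applies. ∎

*Proof of Theorem 1.4.* Let $n_0(N)$ be the upper bound on $n$ in (4). A learner of the kind excluded by the theorem satisfies $\log(TN/\theta)=o(n_0(N))$.

Given $n$, choose the least $N$ with $n_0(N)\ge n$. Regularity gives $n_0(N)=O(n)$. Theorem 5.1 then yields a lattice algorithm running in time $2^{o(n)}$. ∎

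**Corollary 5.2.** *Fix $0<\delta<1$, and assume only that the lattice problems cannot be solved in quantum time $2^{o(n^{1-\delta})}$. Then intersections of*
$$k=\omega\big((\log N)^{\delta/(2-2\delta)}\log\log N\big)$$
*halfspaces cannot be learned in polynomial time.*

*Proof.* We may decrease $k$ so that $k\le N^{1/6}$. For a polynomial-time learner,
$$n_0(N)=\Theta\Big(\frac{k^2\log N}{\log^2k}\Big)=\omega\big((\log N)^{1/(1-\delta)}\big).$$
Choosing $N$ as above gives a lattice algorithm running in time $N^{O(1)}=2^{o(n^{1-\delta})}$. ∎

Under the same assumption, the general theorem in [Tie24, Section 4] needs $k=\omega\big((\log N)^{\delta/(1-\delta)}\log\log N\big)$. Corollary 5.2 halves the exponent of $\log N$.

*Proof of Theorem 1.5.* It suffices to construct an $(n,N,k,2n)$-embedding with margin $N^{-O(1)}$ for every $n\le c\sqrt{N\log k/\log N}$, where $c>0$ is a small constant. Proposition 4.2 and the same choice of $N$ then finish the proof.

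If $k<N^{10}$, the embedding of Theorem 4.1 with $\lfloor\sqrt N/3\rfloor$ halfspaces suffices. Otherwise, put
$$B=\min\Big\{n,\ \Big\lfloor\frac{\log k}{10\log N}\Big\rfloor\Big\},\qquad\eta=\frac\kappa{4(B+1)}.$$

Split the coordinates into $B$ blocks of size at most $\lceil n/B\rceil$. Let $a_j$ and $x_j$ denote the restrictions to block $j$. Define $\ell=(\ell_0,\dots,\ell_B)$ by $\ell_0=z$ and $\ell_j=\langle a_j,x_j\rangle$. On $\Omega_a(2n)$, every coordinate of $\ell$ lies in $[-2n,2n]$.

For each negative point of $\Omega_a(2n)$, round $\ell$ to a nearest point of $(\eta\mathbb Z)^{B+1}$. Let $Y$ be the set of grid points obtained in this way. Then
$$|Y|\le(4n/\eta+3)^{B+1}\le n^{10B}\le k.$$
For $y\in Y$, define
$$q_y(x,z)=\|\ell-y\|^2-2(B+1)\eta^2.$$

A negative point satisfies $q_y\le-\eta^2$ for its own grid point $y$.

Now consider a positive point and any $y\in Y$. The phase of this point is $\ell_0-\sum_{j\ge1}\ell_j$. It differs by at least $2\kappa$ from the phase of the negative point that produced $y$, because a point of $J$ separates the two. Hence
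$$\|\ell-y\|_1\ge2\kappa-(B+1)\eta/2\ge\kappa.$$
By Cauchy–Schwarz, $\|\ell-y\|^2\ge\kappa^2/(B+1)=16(B+1)\eta^2$. So $q_y\ge\eta^2$.

Each $q_y$ is a linear form in $1$, $z$, $z^2$, the coordinates of $x$, and the products of two coordinates from the same block. There are at most $6n^2/B$ such features. This is at most $N$ for small $c$, using $k\le2^N$ in the case $B=n$. All features and coefficients have size $n^{O(1)}$. After normalization, the margin is therefore $n^{-O(1)}$. ∎

## A Missing Lemmas

*Proof of Proposition 4.2.* Fix a lattice $L$ and a width $s>n^4/\lambda_1(L^*)$. Put $d=\sqrt{2n}/s$, so that $d<\lambda_1(L^*)/2$.

Let $\tau=\lambda+e$ be a given point, with $\lambda\in L^*$ and $\|e\|\le d$. We first show how to find $\lambda$ using the learner and samples from $D_{L,s}$. We then use this decoder in Regev's iteration. All subroutines are stopped at their stated time bounds.

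**Generating examples.** Set
$$s_0=\frac s{2n^3},\qquad s_1=\sqrt{s^2+s_0^2},\qquad a=s_1e.$$
Since $s_1\le\sqrt2s$, we have $\|a\|\le2\sqrt n$.

Independently draw $\xi\sim D_{L,s}$, $g\sim\nu_{s_0}$, and $u$ uniform on $\{u\in[0,1):\mathrm{dist}(u,J)\ge2\kappa\}$. Compute
$$x=\frac{\xi+g}{s_1},\qquad z=\{\langle\xi,\tau\rangle+u\},\qquad y=\sigma(u),$$
and output the example $(\Phi(x,z),y)$. This does not require knowing $e$.

We have $ss_0/s_1\ge s_0/\sqrt2\ge\sqrt n/\lambda_1(L^*)$. By Fact 3.1(a), the distribution of $x$ is within $4\cdot2^{-n}$ of $\nu_1$. The distribution of $u$ is within $8\kappa$ of uniform. Hence $(x,z)$ is within $8\kappa+4\cdot2^{-n}$ of
$$P=\nu_1\times\mathrm{Unif}[0,1).$$

Since $\langle\xi,\lambda\rangle$ is an integer,
$$z-\langle a,x\rangle\equiv u-\langle g,e\rangle\pmod1.$$
Call a draw *good* if $\|g\|\le s_0\sqrt n$, $\|x\|\le\sqrt n$ and $|\langle a,x\rangle|\le R$. A good draw has $|\langle g,e\rangle|\le s_0\sqrt n\,d\le\kappa$. It therefore satisfies $(x,z)\in\Omega_a(R)$ and $y=f_a(x,z)$.

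The probability that a draw is not good is
$$p_{\rm bad}\le2^{-\Omega(n)}+2\exp\big(-\pi R^2/(4n)\big).$$
The second term can be omitted when $R\ge2n$.

**Learning.** Apply Fact 3.2 with $\zeta=\kappa$. The boosted learner uses $m'=(nm/\theta)^{O(1)}$ examples. Note that $nm/\theta\le TN/\theta\le2^{c_1n}$. For small $c_1$ and large $C_1$, we therefore have
$$p_{\rm bad}\le\min\{\kappa,\ 1/(100m')\}.$$

The learner's input is then within $0.01$ of $m'$ independent good draws, which are labeled by $F_a$. So with probability at least $0.98$, it returns a hypothesis $h$ with error at most $\kappa$ on good draws. In that case, $H=h\circ\Phi$ satisfies
$$\Pr_P[H\ne f_a]\le\kappa+p_{\rm bad}+8\kappa+4\cdot2^{-n}\le11\kappa.\tag{6}$$

**Estimating the offset.** Let $\Delta=1/(8\sqrt n)$, and let $\mathbf 1_j$ be the $j$-th standard basis vector. Draw $x\sim\nu_1$ and uniform $z,z'\in[0,1)$ independently, and set
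$$Z_j=H(x+\Delta\mathbf 1_j,z)\,H(x,z')\,\exp\big(2\pi i(z-z')\big).$$

For every real $t$,
$$\int_0^1\sigma(z-t)\exp(2\pi iz)\,dz=-\frac2\pi\exp(2\pi it).$$
If $H$ were equal to $f_a$, the mean of $Z_j$ would thus be $\frac4{\pi^2}\exp(2\pi i\Delta a_j)$, where $a_j$ is the $j$-th coordinate of $a$.

The likelihood ratio of $x+\Delta\mathbf 1_j$ with respect to $\nu_1$ has second moment $\exp(2\pi\Delta^2)\le2$. By (6) and Cauchy–Schwarz, $H$ differs from $f_a$ at the shifted point with probability at most $\sqrt{22\kappa}$. Hence
$$\Big|\mathbb E Z_j-\frac4{\pi^2}\exp(2\pi i\Delta a_j)\Big|=O(1/n).$$

Averaging $O(n^3)$ copies of each $Z_j$ estimates all these means within $1/n$, except with probability $0.01$. Since $|2\pi\Delta a_j|\le\pi/2$, the argument of the estimate determines $a_j$ within $O(1/(n\Delta))=O(n^{-1/2})$.

Dividing by $s_1$, we obtain with probability at least $0.97$ a vector $e'$ with
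$$\|e'-e\|_\infty=O\Big(\frac1{s\sqrt n}\Big)\le\frac d{2\sqrt n}.$$
Repeat the whole procedure $K$ times and take coordinatewise medians. The result satisfies $\|e'-e\|\le d/2$, except with probability $2^{-\Omega(K)}$.

**Exact decoding.** The point $2(\tau-e')$ lies within distance $d$ of $2\lambda\in L^*$, so we can apply the same procedure to it. After $n$ rounds, we have a point within $d$ of $2^n\lambda$. Dividing by $2^n$ gives a point within $2^{-n}d$ of $\lambda$.

Babai's algorithm [Bab86] approximates the closest vector within a factor $2^{n/2}$ in polynomial time. On this point it returns a vector of $L^*$ within $2d<\lambda_1(L^*)$ of $\lambda$, which must be $\lambda$ itself. The decoder fails with probability at most $n2^{-\Omega(K)}$.

**The quantum iteration.** The oracle queries in Fact 3.1(c) have $\mathrm{poly}(n)$ bits. Choose $K=\mathrm{poly}(n)$ large enough for a union bound over all valid queries. Fix the decoder's coins and its list of samples from $D_{L,s}$. With probability at least $1-2^{-n}$, the result is a deterministic classical algorithm that answers every valid query correctly.

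Both the running time of this algorithm and the length $M_0$ of its list are $(TN/\theta)^{O(1)}$. Using it as the oracle, run Fact 3.1(c) a total of $M_0$ times. Since $\sqrt n/(\sqrt2d)=s/2$, this converts $M_0$ samples from $D_{L,s}$ into $M_0$ samples from $D_{L,s/2}$. The total variation error is at most $2^{-n}+M_02^{-\Omega(n)}$, which is $2^{-\Omega(n)}$ for small $c_1$.

Finally, let $s^*>n^4/\lambda_1(L^*)$ be any requested width. Then $s^*>\lambda_n(L)$, so Fact 3.1(b) supplies a list at width $2^{2n}s^*$. Halving the width $2n$ times gives samples from $D_{L,s^*}$, with total error $2^{-\Omega(n)}$. Fact 3.1(d) now solves both lattice problems in time $(TN/\theta)^{O(1)}$. ∎
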